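\documentclass[a4paper]{amsart}

\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}

\newcommand{\mc}{\mathcal}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\pl}{\partial}
\newcommand{\til}{\widetilde}
\newcommand{\cjg}{\langle}
\newcommand{\cjd}{\rangle}
\newcommand{\ndemi}{\frac{n}{2}}
\newcommand{\tra}{\operatorname{Tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dev}{\operatorname{dev}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\HS}{\mathrm{HS}}
\def\qed{\hfill$\square$\medskip}

\begin{document}

\title[Conformal Laplacians and the number of resonances]
{Conformal Laplacians of high order and the number of resonances
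on hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 58J50, Secondary 35P25, 53C18}

\begin{abstract}
On a closed locally conformally flat manifold of dimension $n\geq 2$, we prove
that the $k$-th conformal Laplacian has $o(k^n)$ non-positive eigenvalues as
$k\to\infty$ if and only if the fundamental group is infinite. For every
conformally compact manifold which is hyperbolic near infinity, this determines
the difference between the numbers of scattering poles and of resonances in a
disc of radius $R$, up to $o(R^{n+1})$. The optimal lower bounds of Perry and
Borthwick for scattering poles then pass to the poles of the resolvent. In
particular, a non-trivial convex co-compact quotient of $\hh^{n+1}$ with non-zero
Euler characteristic has between $C^{-1}R^{n+1}$ and $CR^{n+1}$ resonances in a
large disc.
\end{abstract}
\maketitle

\section{Introduction}

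Our aim is to bound from below, with the optimal exponent, the number of
resonances of a convex co-compact hyperbolic manifold in any dimension. Trace
formulas give such a bound for the poles of the scattering operator. Guillarmou
\cite{G} showed that these consist of the resonances and of an extra term, made
of the kernels of the conformal Laplacians of the boundary. He asked for a study
of these kernels that would yield a lower bound for the resonances alone. We
carry out this study for all locally conformally flat boundaries.

Let $(X,g)$ be a conformally compact manifold of dimension $n+1\geq 3$ which is
\textsl{hyperbolic near infinity}, that is, of curvature $-1$ outside a compact
set. The resolvent $R(\la)=(\Delta_g-\la(n-\la))^{-1}$ continues meromorphically
from $\{\Re(\la)>\ndemi\}$ to $\cc$, see \cite{MM,GZ1}. Its poles are the
\textsl{resonances}, and the multiplicity $m(\la_0)$ is the rank of the residue
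at $\la_0$.

Near each point of the boundary $\pl\bar{X}$, the metric is that of the
half-space model of $\hh^{n+1}$ \cite[Lem.~3.1]{GZ1}. Thus $\pl\bar{X}$ is
\textsl{locally conformally flat}, by which we mean that it carries an atlas whose
transition maps are M\"obius transformations (for $n\geq 3$ this is the usual
notion). On such a manifold the $k$-th \textsl{conformal Laplacian} $P_k$ of
\cite{GJMS} exists for every $k\in\nn$: it is the conformally covariant operator
equal to $\Delta^k$ in each chart. Up to a constant, it is the local part of the
residue of the scattering operator at $\ndemi+k$, by Graham-Zworski \cite{GRZ}.

Set $d_k:=\dim\ker P_k$. By the theorem of \cite{G}, which extends \cite{BP} and
is completed in \cite[Prop.~2.1]{GN}, the multiplicity of the scattering pole at
a point $\la_0$ with $\Re(\la_0)<\ndemi$ is $m(\la_0)-m(n-\la_0)$, increased by
$d_k$ when $\la_0=\ndemi-k$. Resonances and, up to a bounded error, scattering
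poles are therefore counted by
\[N(R):=\sum_{|\la|\leq R}m(\la),\qquad
N_{sc}(R):=N(R)+\sum_{|\ndemi-k|\leq R}d_k.\]

The upper bound
\begin{equation}\label{upper}
N_{sc}(R)=O(R^{n+1})
\end{equation}
is due to Patterson-Perry \cite{PP} for hyperbolic quotients, and to Cuevas-Vodev
\cite{CV} and Borthwick \cite[Th.~1.1]{B} in general. Following \cite{BCHP}, we
call $(X,g)$ \textsl{strongly hyperbolic near infinity} if it is isometric,
outside compact sets, to a convex co-compact hyperbolic manifold. In that case
there is $c>0$ such that for large $R$
\begin{equation}\label{lower}
N_{sc}(R)\geq c\,b(X,g)R^{n+1},\qquad
b(X,g):=\begin{cases}
|0\text{-vol}(X,g)| & \text{if $n$ is odd,}\\
|\chi(X)| & \text{if $n$ is even,}
\end{cases}
\end{equation}
where $0$-vol is the renormalized volume and $\chi$ the Euler characteristic.
This was proved by Perry \cite{P} for hyperbolic quotients and by Borthwick
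\cite[Th.~1.3]{B} in the form above, following the work of Guillop\'e-Zworski
\cite{GZ2} on surfaces.

For surfaces all the $d_k$ vanish. In higher dimension they may account for the
whole of (\ref{lower}): if $n$ is even, $\hh^{n+1}$ has no resonance and
$d_k\sim 2k^n/n!$. Guillarmou-Naud \cite[Prop.~2.2]{GN} found that the $d_k$ are
bounded when the boundary is conformal to a manifold of constant non-positive
curvature. Borthwick-Christiansen-Hislop-Perry \cite{BCHP} avoided the $d_k$ by
perturbing the metric, and obtained $\limsup\log N(R)/\log R=n+1$ for generic
compactly supported perturbations. For a general boundary, the only estimate on
the $d_k$ that we know of is the one contained in (\ref{upper}), which has the
same order as (\ref{lower}).

We prove that spherical boundaries are the only obstruction. For a closed locally
conformally flat manifold $M$, let $i_k(M)$ be the number of eigenvalues $\leq 0$
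of $P_k$, with multiplicities. It does not depend on the metric chosen in the
conformal class, and $i_k(M)\geq\dim\ker P_k$.

\begin{theo}\label{main}
Let $M$ be a closed connected locally conformally flat manifold of dimension
$n\geq 2$. Then
\[i_k(M)=o(k^n)\quad\text{as } k\to\infty\]
if and only if $\pi_1(M)$ is infinite.
\end{theo}

\begin{theo}\label{res}
Let $(X,g)$ be conformally compact, hyperbolic near infinity and of dimension
$n+1\geq 3$. Let $M_0$ be the union of the components of $\pl\bar{X}$ with finite
fundamental group.

\noindent\emph{(i)} As $R\to\infty$,
\[N_{sc}(R)-N(R)=\frac{\chi(M_0)}{(n+1)!}R^{n+1}+o(R^{n+1}).\]
\emph{(ii)} Suppose that $(X,g)$ is strongly hyperbolic near infinity, that
$b(X,g)\neq0$, and that $n$ is odd or $M_0$ is empty. Then there is $C>0$ such
that for large $R$
\begin{equation}\label{sharp}
C^{-1}R^{n+1}\leq N(R)\leq CR^{n+1}.
\end{equation}
\emph{(iii)} Let $X=\Gamma\backslash\hh^{n+1}$, where $\Gamma\neq\{1\}$ is
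convex co-compact, torsion free and orientation preserving. Then (\ref{sharp})
holds if $\chi(X)\neq 0$. Moreover, for all $h\in C_0^\infty(0,\infty)$,
\begin{equation}\label{weyl}
\lim_{R\to\infty}\frac{1}{R^{n+1}}\sum_{\la}m(\la)
\int_0^\infty e^{(\la-\ndemi)t/R}h(t)\,dt
=2\chi(X)\int_0^\infty\frac{h(t)}{t^{n+1}}\,dt.
\end{equation}
\end{theo}

\textsl{Remark 1}: by (\ref{weyl}), the resonances of a non-trivial quotient
determine its Euler characteristic. If $\chi(X)<0$, the $d_k$ enter the trace
formula (\ref{trace}) with a sign which is favourable for a lower bound. If
$\chi(X)>0$ they compete with the resonances, as $\hh^{n+1}$ shows.

\medskip
\textsl{Remark 2}: like (\ref{lower}), our lower bound requires $b(X,g)\neq 0$.
We do not prove (\ref{sharp}) for quotients with $\chi(X)=0$.

\medskip
\textsl{Remark 3}: the kernels need not be bounded. If $n$ is even and $M$ is the
quotient of $\rr^n\setminus\{0\}$ by a dilation, the homogeneous polynomials of
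degree $k-\ndemi$ define elements of $\ker P_k$, so $d_k\geq ck^{n-1}$. We do not
know whether $o(k^n)$ can be replaced by $O(k^{n-1})$ in Theorem \ref{main}.
Negative eigenvalues of $P_k$, for fixed $k$ and varying conformal class, are
studied in \cite{CGJP}.

\medskip
The difficulty in Theorem \ref{main} is that multiplying by a cut-off function
can change the energy $\int|\nabla^ku|^2$ by a factor $C^k$, whereas we need a
count which is exact at order $k^n$. We proceed in three steps. In Section 3 we
show that $P_k$ is positive on the functions vanishing to order $k$ on a
sufficiently dense finite set $E$, chosen independently of $k$. This space has
codimension about $|E|k^n/n!$. In Section 4 we construct further positive
directions. They are wave packets supported in round balls, and their phase
space is the space of round spheres of codimension two. In Section 5 we show that
removing a point from the universal cover of $M$ removes a volume at least $1/n!$
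from this phase space, unless the cover is $S^n$ or $\rr^n$. The packets then
make up for all but $o(k^n)$ of the codimension.

\section{Background on conformal Laplacians and wave packets}

We write $S^n=\rr^n\cup\{\infty\}$, $D=-i\nabla$ and $\Delta=|D|^2$. The tensor of
all derivatives of order $k$ of $u$ is $\nabla^ku$, with its Euclidean norm. We
denote by $\|\cdot\|$ the norm of $L^2(\rr^n)$ and by $\|\cdot\|_K$ that of
$L^2(K)$. Constants $C$ never depend on $k$.

\subsection{The quadratic form}
If $\kappa$ is a M\"obius transformation with conformal factor $|\kappa'|$, we
have the classical identity
\[\Delta^k(\kappa^*u)=|\kappa'|^{\ndemi+k}(\Delta^ku)\circ\kappa,\qquad
\kappa^*u:=|\kappa'|^{\ndemi-k}u\circ\kappa .\]
A \textsl{chart} of $M$ will be a locally M\"obius map $\iota:U\to M$, not
necessarily injective, with $U\subset\rr^n$ open. A \textsl{density} $f$ on $M$ is
given in each chart by a smooth function $\iota^*f$, these functions being
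related by the maps $\kappa^*$. We omit $\iota^*$ when the chart is clear. A
Schwartz function on $\rr^n$ is a density on $S^n$ which is flat at $\infty$.

The expression $(\Delta^kf)\overline{f'}\,dx$ does not depend on the chart. Its
integral $Q(f,f')$ is the Hermitian form of $P_k$, and we put $Q(f):=Q(f,f)$. If
$f$ has compact support in an injective chart, then
\begin{equation}\label{form}
Q(f,f')=\int\cjg\nabla^kf,\nabla^kf'\cjd\,dx,\qquad
Q(f)=\|\nabla^kf\|^2=\||D|^kf\|^2.
\end{equation}
Since $Q\leq 0$ on a space of densities of dimension $i_k(M)$, every space of
densities on which $Q$ is positive definite has codimension at least $i_k(M)$.

\subsection{Spheres of codimension two}
Let $\mc{O}$ be the set of non-real points of the projective quadric which
complexifies $S^n$. Up to a null set, it consists of the points
$z=y+iv\in\cc^n$ with $v\neq 0$. Writing $z^2=z\cdot z$, we associate with $z$ the
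set
\[\Sigma_z:=\{a\in\rr^n;\ (z-a)^2=0\}.\]
This is the sphere of centre $y$ and radius $|v|$ in the hyperplane $y+v^\perp$.
The remaining points of $\mc{O}$ correspond to spheres through $\infty$. A
M\"obius transformation $\kappa$ acts holomorphically on $\mc{O}$, and
\begin{equation}\label{mob}
(\kappa z-\kappa w)^2=j(z)j(w)(z-w)^2,
\end{equation}
where $j$ is the rational extension of $|\kappa'|$. Hence
$\kappa(\Sigma_z)=\Sigma_{\kappa z}$ and $|\Im\kappa z|=|j(z)||v|$. The real
Jacobian of $\kappa$ is $|j(z)|^{2n}$, so the measure
\[d\mu:=\frac{dy\,dv}{(2\pi)^n|v|^{2n}}=\frac{dy\,d\xi}{(2\pi)^n},\qquad
\xi:=-\frac{v}{|v|^2},\]
is M\"obius invariant. We shall identify $z$ with $(y,\xi)\in\rr^{2n}$.

A \textsl{ball} always means a closed round ball of $S^n$, other than a point or
$S^n$. For a ball $B$, an open set $U$ and a non-empty compact set $F$, we define
\[\mc{L}(B):=\{z;\ \Sigma_z\subset\operatorname{int}B\},\qquad
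\mc{L}(U):=\bigcup_{B\subset U}\mc{L}(B),\qquad
\mc{K}(F):=\mc{O}\setminus\mc{L}(S^n\setminus F).\]
If $S^n$ is viewed in $\rr^{n+1}$, balls are cut out by half-spaces. Thus
$z\in\mc{K}(F)$ exactly when the convex hulls of $\Sigma_z$ and $F$ meet. The
function $a\mapsto(z-a)^2/(1+|a|^2)$ extends to an affine function on
$\rr^{n+1}$, whose zero set is the affine span of $\Sigma_z$. For
$F\subset\rr^n$ and $z\in\cc^n\setminus\rr^n$, it follows that
\begin{equation}\label{hull}
\begin{split}
z\in\mc{K}(F)&\iff 0\in\mc{C}_F(z),\\
z\in\mc{K}(F\cup\{\infty\})&\iff\mc{C}_F(z)\cap(-\infty,0]\neq\emptyset,
\end{split}
\end{equation}
where $\mc{C}_F(z)\subset\cc$ is the convex hull of $\{(z-a)^2;\ a\in F\}$.

\subsection{Wave packets}
Write $x=(x',x_n)$. We fix a Schwartz function
$\varphi(x)=\varphi_1(x')\varphi_2(x_n)$ of norm $1$ such that $\hat{\varphi}_1$
and $\varphi_2$ have compact support. For $\zeta=(y,\xi)\in\rr^{2n}$, let
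\[W_k(\zeta)f(x):=k^{\frac n4}e^{ik\xi\cdot(x-y)}f(\sqrt{k}(x-y)),\qquad
\varphi_{k,\zeta}:=W_k(\zeta)\varphi,\]
and for a measurable set $A\subset\rr^{2n}$ let
\[T_Au:=k^n\int_A\cjg u,\varphi_{k,\zeta}\cjd\varphi_{k,\zeta}\,d\mu(\zeta).\]
Plancherel's formula gives $T_{\rr^{2n}}=1$, hence $0\leq T_A\leq 1$. A sequence
of unit vectors $u_k\in L^2(\rr^n)$ is called a \textsl{packet at} $\zeta$ if the
vectors $W_k(\zeta)^{-1}u_k$ stay in a compact subset of $L^2(\rr^n)$.

\begin{lem}\label{toeplitz}
Let $A\subset\rr^{2n}$ have finite measure, and let $k\to\infty$.

\noindent\emph{(i)} We have $\tra T_A=k^n\mu(A)$ and $\tra(T_A-T_A^2)=o(k^n)$.

\noindent\emph{(ii)} If $u_k$ is a packet at $\zeta$ and
$\zeta\notin\overline{A'}$, then $\|T_{A'}u_k\|^2\leq\cjg T_{A'}u_k,u_k\cjd\to0$.

\noindent\emph{(iii)} Let $Y_k$ be contractions with
$\int_A\|Y_k\varphi_{k,\zeta}\|^2d\mu\to0$. If $u_{k,\zeta}$ is a packet at
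$\zeta$ for each $\zeta\in A$, measurable in $\zeta$, then
$\int_A\|Y_ku_{k,\zeta}\|^2d\mu\to0$.
\end{lem}
\textsl{Proof}: up to a phase, $W_k(\zeta)W_1(w)=W_k(\zeta+w/\sqrt{k})$. Therefore
\[k^{-n}\tra T_A^2=\int\mu\big(A\cap(A-w/\sqrt{k})\big)
|\cjg\varphi,W_1(w)\varphi\cjd|^2d\mu(w)\to\mu(A),\]
which gives (i). In (ii), $\cjg T_{A'}u_k,u_k\cjd$ is at most the integral of
$|\cjg W_k(\zeta)^{-1}u_k,W_1(w)\varphi\cjd|^2$ over a region $|w|\geq c\sqrt{k}$,
and this tends to $0$ by compactness.

For (iii), the functions $f$ such that $\int_A\|Y_kW_k(\zeta)f\|^2d\mu\to 0$ form
a closed subspace of $L^2$. It contains every $W_1(w)\varphi$, because
$\mu((A+w/\sqrt{k})\setminus A)\to0$, so it is all of $L^2$. If $(f_l)$ is an
orthonormal basis, then
\[\|Y_ku_{k,\zeta}\|\leq\sum_{l\leq p}\|Y_kW_k(\zeta)f_l\|+\eps_p(\zeta),\]
where $\eps_p(\zeta)\leq1$ is independent of $k$ and, by compactness, tends to
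$0$ as $p\to\infty$. We conclude by dominated convergence.
\qed

\section{Densities vanishing on a finite set}

We first construct a substitute for multiplication by a cut-off function, which
loses no constant on the derivatives of top order. The polynomial in the proof
is of the kind used in Daubechies' filters \cite{Da}.

\begin{lem}\label{cutoff}
Let $k\in\nn$ and $\tau>0$. With each $\phi\in C^\infty(\rr^n)$ one can associate,
linearly in $\phi$, an operator $\Theta_\phi$ on $C^\infty(\rr^n)$ such that
$\Theta_1=1$ and such that $\Theta_\phi u$ is supported within distance $2/\tau$
of $\supp\phi\cap\supp u$. If $\phi$ has compact support, then
\begin{equation}\label{theta}
\begin{split}
\|\nabla^k\Theta_\phi u\|&\leq\|\phi\nabla^ku\|+(C\tau k)^k\|\phi u\|,\\
\|\Theta_\phi u\|&\leq\Big(\frac{C}{\tau k}\Big)^k\|\phi\nabla^ku\|+\|\phi u\|,
\end{split}
\end{equation}
with $C$ depending only on $n$.
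\end{lem}
\textsl{Proof}: let $\theta$ be a smooth radial function, supported in the unit
ball, with $0\leq\hat{\theta}\leq\hat{\theta}(0)=1$. Put
\[s(\xi):=\hat{\theta}\Big(\frac{\xi}{\tau k}\Big),\qquad
\beta:=\sum_{l=k}^{2k}\binom{2k}{l}(1-s)^ls^{2k-l},\]
\[\Theta_\phi u:=\beta(D)|D|^{-2k}(\nabla^k)^*(\phi\nabla^ku)
+(1-\beta(D))(\phi u).\]
We have $\Theta_1=1$ since $(\nabla^k)^*\nabla^k=|D|^{2k}$. The function
$(1-s)/|\xi|^2$ is entire, because $s$ is radial and $s(0)=1$. By the Paley-Wiener
theorem it is, like $s$, the Fourier transform of a distribution supported in
$\{|x|\leq1/(\tau k)\}$. So $\beta(D)|D|^{-2k}$ and $1-\beta(D)$ are convolutions
with kernels supported in $\{|x|\leq2/\tau\}$.

On $\rr^n$ we have $0\leq\beta\leq1$ and
\[\frac{\beta}{|\xi|^{k}}\leq\Big(\frac{4(1-s)}{|\xi|}\Big)^k
\leq\Big(\frac{C}{\tau k}\Big)^k,\qquad
|\xi|^k(1-\beta)\leq(4|\xi|s)^k\leq(C\tau k)^k.\]
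As $|D|^{-k}(\nabla^k)^*$ has norm $1$, this gives (\ref{theta}).
\qed

In particular $\Theta_\phi u=u$ at distance greater than $2/\tau$ from
$\supp(1-\phi)$. If $\phi\in C_0^\infty(U)$ and $\tau$ is large, $\Theta_\phi$
maps $C^\infty(U)$ to $C_0^\infty(U)$.

Let $M$ be closed and locally conformally flat, with an auxiliary Riemannian
distance. For a finite set $E\subset M$, we denote by $\mc{H}_k(E)$ the space of
densities whose derivatives of order $\leq k$ vanish on $E$. Its codimension is
$|E|\binom{k+n}{n}$.

\begin{prop}\label{high}
Let $\iota_i:U_i\to M$ be finitely many charts, let $K_i\subset U_i$ be compact
sets and let $a\geq1$. There exist $\eps,C,k_0>0$ such that, if $E$ is
$\eps$-dense in $M$ and $k\geq k_0$, then every $f\in\mc{H}_k(E)$ satisfies
\begin{equation}\label{garding}
\sum_i\Big(\|\nabla^k\iota_i^*f\|_{K_i}^2+(ak)^{2k}\|\iota_i^*f\|_{K_i}^2\Big)
\leq CQ(f).
\end{equation}
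\end{prop}
\textsl{Proof}: after adding charts, we can assume that there are compact sets
$K_i'\subset\operatorname{int}K_i$ whose images cover $M$. Suppose that the
statement is false. We obtain a sequence of triples $(k,E,f)$ with $k\to\infty$,
with $E$ being $\eps$-dense and $\eps\to0$, and with $f\in\mc{H}_k(E)$, such that
the left-hand side of (\ref{garding}) equals $1$ and $\limsup Q(f)\leq0$. All
limits below are taken along this sequence.

Call a sequence of functions $u$ on an open set $U\subset\rr^n$
\textsl{admissible} if, for each compact $K\subset U$,
\[\|\nabla^ku\|_K=O(1),\qquad k\|u\|_K^{1/k}\to0 .\]
Admissible sequences form a vector space. If $u$ is admissible and
$\phi\in C_0^\infty(U)$, we let $\tau$ tend to infinity slowly in (\ref{theta}).
Then $\Theta_\phi u$ is admissible and
$\|\nabla^k\Theta_\phi u\|\leq\|\phi\nabla^ku\|+o(1)$.

Let us see how this behaves under a M\"obius bijection $\kappa:U'\to U$. If
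$\phi=1$ near $K$, the invariance of $Q$ and (\ref{form}) give
\[\|\nabla^k\kappa^*u\|_{\kappa^{-1}(K)}\leq\|\nabla^k\kappa^*\Theta_\phi u\|
=\|\nabla^k\Theta_\phi u\|\leq\|\phi\nabla^ku\|+o(1).\]
Local $L^2$ norms change at most by a factor $C^k$, so $\kappa^*u$ is admissible.
Suppose moreover that $|\nabla^ku|^2dx$ and $|\nabla^k\kappa^*u|^2dx$ converge
weakly to $\sigma$ and $\sigma'$. The same inequality gives
$\kappa_*\sigma'(\operatorname{int}K)\leq\int\phi^2d\sigma$ for all such $K$ and
$\phi$. Hence $\kappa_*\sigma'\leq\sigma$, and equality holds by symmetry.
Admissibility is therefore a local property of sequences of densities, independent
of the chart. By polarization, if $u$ and $u'$ are admissible on $M$, then along a
subsequence the measures $\cjg\nabla^ku,\nabla^ku'\cjd dx$ converge in all charts
to (the pull-backs of) a single measure $\sigma(u,u')$ on $M$.

Next we check that $f$ is admissible. Apply Lemma \ref{cutoff} with $\tau$ large
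but fixed, and with $\phi$ supported in $K_i$ and equal to $1$ near $K_i'$. The
function $w=\Theta_\phi f$ equals $f$ on a fixed neighbourhood of $K_i'$, and
$\|w\|+\|\nabla^kw\|\leq C^k$. By Fourier inversion, $|\nabla^{k-n}w|\leq C^k$
everywhere. Each point of $K_i'$ is within distance $C\eps$ of
$\iota_i^{-1}(E)$, so Taylor's formula yields
\[\sup_{K_i'}|f|\leq C^k\frac{\eps^{k-n}}{(k-n)!}.\]
As $\eps\to0$, it follows that $k\|f\|_K^{1/k}\to0$ for every compact subset $K$
of every chart. Thus $f$ is admissible on the sets $\operatorname{int}K_i$, hence
on $M$. Moreover $(ak)^{k}\|f\|_{K_i}\to0$, so
$\sum_i\|\nabla^kf\|^2_{K_i}\to1$, and the positive measure $\sigma(f,f)$ is not
zero.

Finally, choose $\phi_1,\dots,\phi_q$, supported in injective charts, such that
the sets $\supp(1-\phi_l)$ have empty intersection. Define successively, with
$\tau\to\infty$ slowly,
\[f_l:=\Theta_{\phi_l}(f-f_1-\dots-f_{l-1}).\]
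These sequences are admissible. The density $f-\sum_lf_l$ is supported within
distance $o(1)$ of each $\supp(1-\phi_l)$, so it is eventually zero. By
(\ref{form}), along a subsequence,
\[Q(f)=\sum_lQ(f_l,f)\to\sum_l\sigma(f_l,f)(M)=\sigma(f,f)(M)>0.\]
This is a contradiction.
\qed

\section{Round balls and finite sets in the sphere}

\subsection{Packets supported in a ball}
The operator $|D|^k$ maps $(C_0^\infty(\rr^n),Q)$ isometrically into $L^2$. The
next lemma says that the image of the densities supported in a ball $B$ fills the
region $\mc{L}(B)$ of phase space.

\begin{lem}\label{packets}
Let $B$ be a ball. There exist an open subset $\mc{L}'(B)$ of $\mc{L}(B)$ with
null complement, a measure preserving diffeomorphism $\varpi$ from $\mc{L}'(B)$
onto an open subset of $\rr^{2n}$, and densities $\psi_{k,z}$ supported in $B$,
with the following properties. On any compact subset of $\mc{L}'(B)$, they are
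defined for large $k$, depend smoothly on $z$, and satisfy
\begin{equation}\label{gram}
Q(\psi_{k,z},\psi_{k,z'})=\cjg\varphi_{k,\varpi(z)},\varphi_{k,\varpi(z')}\cjd .
\end{equation}
In every M\"obius coordinate on $S^n$ for which $\infty\notin B$, the sequence
$|D|^k\psi_{k,z}$ is a packet at $z$.
\end{lem}
\textsl{Proof}: we start in a coordinate where $B=\{x_n\geq0\}\cup\{\infty\}$,
and use the Wiener-Hopf factor
\[L(\xi):=|\xi'|+i\xi_n=|\xi|e^{i\vartheta(\xi)}.\]
For $\xi'\neq0$, put $\varpi(y,\xi):=(q,\xi)$ with $q=y-\nabla\vartheta(\xi)$.
Equivalently, $z=q-i(\nabla L/L)(\xi)$. The minimum of $x_n$ on $\Sigma_z$ is
$y_n-|v'|$, and $\pl_n\vartheta=|\xi'|/|\xi|^2=|v'|$. So $z\in\mc{L}(B)$ if and
only if $q_n>0$. We define
\[\mc{L}'(B):=\mc{L}(B)\cap\{\xi'\neq0\},\qquad
\psi_{k,z}:=L(D)^{-k}W_k(q,\xi)\varphi.\]
For large $k$, the function $W_k(q,\xi)\varphi$ is supported in $\{x_n>0\}$, and
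its Fourier transform is supported at positive distance from $\{\xi'=0\}$. On such
functions $L(D)^{-1}=\int_0^\infty e^{-t|D'|}e^{-t\pl_n}dt$. Hence $\psi_{k,z}$ is
a Schwartz function supported in $B$, and (\ref{gram}) holds because
$|L(\xi)|=|\xi|$.

To change coordinates, we describe the localization of $\psi_{k,z}$ in an
invariant way. A conformal vector field $Z$ of $S^n$ has polynomial coefficients.
It acts on densities by $ikA_Z$, where
\[A_Z:=Z(x)\cdot\frac{D}{k}+\frac{i}{n}\Big(1-\frac{n}{2k}\Big)\dive Z(x).\]
Set $p_Z(z):=Z(z)\cdot\xi+\frac in\dive Z(z)$. With $\ell(x)=(x-\bar{z})^2$, we
have
\[ip_Z(z)=\frac{Z\cdot\nabla\ell-\frac1n(\dive Z)\ell}{\ell}(z).\]
The numerator is the action of $Z$ on $\ell$ for the transformation law
$\ell\mapsto j^{-1}\ell\circ\kappa$. By (\ref{mob}), this law takes
$(x-\kappa\bar z)^2$ to a constant multiple of $(x-\bar z)^2$. So $p_Z(z)$ does not
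depend on the M\"obius coordinate. We claim that, for fixed $Z$ and $z$,
\begin{equation}\label{moment}
Q\big((A_Z-p_Z(z))\psi_{k,z}\big)=O(1/k).
\end{equation}
Indeed, conjugation by $L(D)^{-k}W_k(q,\xi)$ turns $D_l/k$ and $x_l$ into
\[\xi_l+\frac{D_l}{\sqrt{k}},\qquad
q_l+\frac{x_l}{\sqrt{k}}-i\frac{\pl_lL}{L}\Big(\xi+\frac{D}{\sqrt{k}}\Big).\]
These operators preserve the space of Schwartz functions with Fourier transform
supported in $\supp\hat{\varphi}_1\times\rr$. On this space they are equal to
$\xi_l+O(k^{-1/2})$ and $z_l+O(k^{-1/2})$, in the Schwartz seminorms. Since $A_Z$
is a polynomial in $x$ and $D/k$, the claim follows.

The estimate (\ref{moment}) remains true in any M\"obius coordinate. Take one with
$\infty\notin B$, and let $(y,\xi)$ now denote the new coordinates of $z$. Write
$|D|^k\psi_{k,z}=W_k(y,\xi)f_k$, so that $\|f_k\|=1$. For translations,
(\ref{moment}) says that $\|Df_k\|\leq C$. For the rotations and the dilation
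centred at $y$, we have $p_Z(z)=0$, and $|D|^kA_Z|D|^{-k}$ equals respectively
\[\frac1k\big((x-y)_lD_m-(x-y)_mD_l\big),\qquad
\frac1k\Big((x-y)\cdot D-\frac{in}{2}\Big).\]
With $w(\eta)=\xi+\eta/\sqrt{k}$, we deduce that $w\wedge\nabla\hat{f}_k$ and
$w\cdot\nabla\hat{f}_k$ are bounded in $L^2$. Thus
\[\big\||\eta|\hat{f}_k\big\|+\big\||w|\nabla\hat{f}_k\big\|\leq C.\]
Since $w\to\xi\neq0$ locally uniformly, Rellich's theorem shows that the $f_k$
stay in a compact subset of $L^2$.
\qed

Suppose that $\infty\notin B$ and that $A$ is measurable and relatively compact in
$\mc{L}'(B)$. We define
\[V_A:L^2(A,k^n\mu)\to L^2(\rr^n),\qquad
V_Ac:=k^n\int_Ac(z)|D|^k\psi_{k,z}\,d\mu(z).\]
By (\ref{gram}), $V_A^*V_A$ has the same non-zero eigenvalues as $T_{\varpi(A)}$.
In particular $\|V_A\|\leq1$. For a bounded operator $Y$, the Hilbert-Schmidt norm
of $YV_A$ is given by
\begin{equation}\label{hs}
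\|YV_A\|_{\HS}^2=k^n\int_A\|Y|D|^k\psi_{k,z}\|^2d\mu(z).
\end{equation}

\subsection{Distributions supported on a finite set}
Let $F\subset\rr^n$ be compact, with at least two points, and put
\[\mc{V}(F):=\mu\big(\mc{K}(F\cup\{\infty\})\setminus\mc{K}(F)\big).\]
For $z=y+ir\omega$ with $|\omega|=1$, we have
$(z-a)^2=|y-a|^2-r^2+2ir\,\omega\cdot(y-a)$. Let $t_-(\omega)$ and $t_+(\omega)$ be
the minimum and the maximum of $\omega\cdot a$ on $F$. Then $\mc{C}_F(z)$ meets
the real axis when $t:=\omega\cdot y\in[t_-,t_+]$. Its largest real point is
$r_F^2-r^2$, where $r_F(\omega,y)^2$ is the maximum of $\int|y-a|^2d\nu(a)$ over
the probability measures $\nu$ on $F$ such that $\int\omega\cdot a\,d\nu(a)=t$.
By (\ref{hull}), integrating $r^{-n-1}dr$ over $r>r_F$, we find
\begin{equation}\label{vol}
\mc{V}(F)=\frac{1}{n(2\pi)^n}\int_{S^{n-1}}\int_{t_-}^{t_+}I_F(\omega,t)\,dt\,d\omega,
\qquad I_F(\omega,t):=\int_{\omega\cdot y=t}r_F^{-n}\,dy.
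\end{equation}
If $F=\{a,b\}$, then $r_F^2=|y-c|^2+|c-a||c-b|$, where $c$ is the point of the
segment $[a,b]$ with $\omega\cdot c=t$. Therefore
\begin{equation}\label{twopoints}
I_{\{a,b\}}(\omega,t)=\frac{|S^{n-1}|}{2\sqrt{(t-t_-)(t_+-t)}}\,
\frac{|\omega\cdot(a-b)|}{|a-b|}.
\end{equation}
Let $\alpha_n$ be the volume of the unit ball of $\rr^n$. Since
$\int_{S^{n-1}}|\omega_1|d\omega=2\alpha_{n-1}$ and $\mc{K}(\{a,b\})$ is a null
set, we obtain
\begin{equation}\label{triangle}
\mu(\mc{K}(\{a,b,\infty\}))=\frac{\pi\alpha_n\alpha_{n-1}}{(2\pi)^n}=\frac{1}{n!}.
\end{equation}
This is also the leading coefficient of the dimension of the space of $k$-jets at
a point. We now exploit this equality by comparing a dimension with a trace, in
the spirit of Landau \cite{La}.

Let $F=\{a_1,\dots,a_m,\infty\}$ with $m\geq2$. Let $\mc{T}_k(F)$ be the space of
$u\in L^2(\rr^n)$ such that the distribution $\Lambda=|D|^ku\in H^{-k}(\rr^n)$ is
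supported in $\{a_1,\dots,a_m\}$, and let $\Pi_{k,F}$ be the orthogonal projection
onto it. Such a distribution has order less than $k$. Hence
\begin{equation}\label{orth}
\Pi_{k,F}|D|^kf=0\quad\text{if $f\in C_0^\infty(\rr^n)$ has zero $k$-jet at }
a_1,\dots,a_m.
\end{equation}

\begin{prop}\label{finite}
We have $\mu(\mc{K}(F))=(m-1)/n!$, and
\[\lim_{k\to\infty}\int_{\mc{K}(F)}\|(1-\Pi_{k,F})\varphi_{k,z}\|^2d\mu(z)=0 .\]
\end{prop}
\textsl{Proof}: set $\rho_k(z):=\|\Pi_{k,F}\varphi_{k,z}\|^2\in[0,1]$. The product
of $|\xi|^{-k}$ with a non-zero polynomial is never in $L^2$. So $u\in\mc{T}_k(F)$
is determined by the components of $\Lambda$ at $a_2,\dots,a_m$, and
\begin{equation}\label{dimupper}
\int_{\rr^{2n}}\rho_k\,d\mu=k^{-n}\dim\mc{T}_k(F)\leq\frac{m-1}{n!}+o(1).
\end{equation}

We first show that $\rho_k$ is small outside $\mc{K}(F)$. Let $B$ be a ball
disjoint from $F$, and let $A$ be open and relatively compact in $\mc{L}'(B)$. By
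(\ref{orth}), $V_AV_A^*\leq1-\Pi_{k,F}$. With $u_{k,z}=|D|^k\psi_{k,z}$, Lemma
\ref{toeplitz}(ii) then gives
\[k^n\int_A\rho_k\,d\mu=\tra(\Pi_{k,F}T_A)\leq\tra T_A-\tra(V_A^*T_AV_A)
=k^n\int_A\cjg T_{A^c}u_{k,z},u_{k,z}\cjd d\mu=o(k^n).\]
Countably many such sets $A$ cover almost all of the complement of $\mc{K}(F)$.
Since $\rho_k\leq1$, the integral of $\rho_k$ over any bounded subset of
$\rr^{2n}\setminus\mc{K}(F)$ tends to $0$.

We next show that no mass escapes to infinity. Fix a small $\eta>0$ and put
$J=\lfloor\eta k\rfloor$. Let $\mc{T}'\subset\mc{T}_k(F)$ correspond to the
distributions
\[\Lambda=\sum_{l=1}^m\sum_{|\alpha|\leq k-2J}c_{l\alpha}\pl^\alpha\delta_{a_l}
\quad\text{with}\quad\hat{\Lambda}(\xi)=O(|\xi|^{k+2J})\text{ at }\xi=0.\]
For large $k$,
\[\dim\mc{T}'\geq m\binom{k-2J+n}{n}-\binom{k+2J+n}{n}
\geq\frac{m-1-C\eta}{n!}k^n,\]
with $C$ independent of $\eta$. Let $u\in\mc{T}'$ have norm $1$. We test $\Lambda$
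on $\Theta_\phi((x-a_l)^\alpha)$, where $\phi$ is a cut-off function near $a_l$ and
$\tau$ is large and fixed. By (\ref{theta}), $\alpha!\,|c_{l\alpha}|\leq(Ck)^k$.
For $\xi\in\cc^n$ with $|\Im\xi|\leq k$, this implies
$|\hat{\Lambda}(\xi)|\leq(Ck)^k\max(1,|\xi|/k)^{k-2J}$. Using the Schwarz lemma in
$\{|\xi|\leq k\}$, we get in the same region
\[|\hat{\Lambda}(\xi)|\leq C^k|\xi|^kw(\xi)^{2J},\qquad
w(\xi):=\min(|\xi|/k,k/|\xi|).\]
Now $\hat{u}=(\xi^2)^{-k/2}\hat{\Lambda}$. For real $\xi\neq0$, Cauchy's estimate
on discs of radius $\frac14\min(|\xi|,k)$ gives
\[|\pl_l^{\,j}\hat{u}(\xi)|+|(\xi_l/k)^J\hat{u}(\xi)|\leq C^kw(\xi)^J,
\qquad 0\leq j\leq J.\]
Hence $\|x_l^Ju\|+\|(D_l/k)^Ju\|\leq C^k$. By H\"older's inequality, $\|x_lu\|$ and
$\|D_lu/k\|$ are at most $C^{k/J}$, which is bounded in $k$.

The marginals in $y$ and $\xi$ of the probability measure
$k^n|\cjg u,\varphi_{k,z}\cjd|^2d\mu$ are the distributions of $x$ and $D/k$ in the
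state $u$, convolved with measures whose second moments are $O(1/k)$. So this
measure gives mass at least $1-\eta$ to a bounded set which depends on $\eta$ but
not on $u$ or $k$. We sum over an orthonormal basis of $\mc{T}'$, use the first
part of the proof and let $\eta\to0$. The result is
\begin{equation}\label{dimlower}
\liminf_{k\to\infty}\int_{\mc{K}(F)}\rho_k\,d\mu\geq\frac{m-1}{n!}.
\end{equation}

If $m=2$, then (\ref{triangle}) and (\ref{dimlower}) force $\rho_k\to1$ in
$L^1(\mc{K}(F))$. In general, a convex polygon which meets $(-\infty,0]$ has an
edge which meets it. By (\ref{hull}), $\mc{K}(F)$ is thus the union of the sets
$\mc{K}(F')$ with $F'=\{a_l,a_{l'},\infty\}$. As $\mc{T}_k(F')\subset\mc{T}_k(F)$,
we again have $\rho_k\to1$ in $L^1(\mc{K}(F))$. This is the second assertion, and
the first follows from (\ref{dimupper}) and (\ref{dimlower}).
\qed

The first assertion computes the measure of the planes of codimension two which
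meet an ideal polytope of $\hh^{n+1}$. It is a form of the Gauss-Bonnet formula of
hyperbolic integral geometry, see \cite{So}. We need the following consequence.

\begin{lem}\label{onepoint}
If $F\subset\rr^n$ is compact with at least two points, then $\mc{V}(F)=1/n!$.
\end{lem}
\textsl{Proof}: for finite $F$ this follows from Proposition \ref{finite} and the
invariance of $\mu$. In general, take an increasing sequence of finite sets $F_l$
whose union is dense in $F$. The corresponding endpoints $t^l_\pm$ tend to
$t_\pm$. For $t_-<t<t_+$, the function $r_{F_l}$ increases to $r_F$, because the
convex hulls of $\{(\omega\cdot a,|y-a|^2);\ a\in F_l\}$ increase to a dense subset
of that of $F$. Applying (\ref{twopoints}) to two points of $F_l$ at which
$t^l_\pm$ are attained, we see that
\[I_{F_l}(\omega,t)\leq\tfrac12|S^{n-1}|\big((t-t^l_-)(t^l_+-t)\big)^{-1/2}
\quad\text{on }(t^l_-,t^l_+).\]
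Thus $I_{F_l}\to I_F$ almost everywhere. The majorants converge almost everywhere,
and they all have the same integral as their limit. We can therefore pass to the
limit in (\ref{vol}).
\qed

\section{Non-positive eigenvalues and resonances}

\subsection{The phase space of a locally conformally flat manifold}
Let $M$ be closed, connected and locally conformally flat. We denote by $\til{M}$
its universal cover, by $G$ the group of deck transformations and by
$\dev:\til{M}\to S^n$ the developing map. In this subsection we assume that
$\til{M}$ is not M\"obius equivalent to $S^n$ or $\rr^n$.

As in Kulkarni-Pinkall \cite{KP}, a \textsl{ball} of $\til{M}$ is a compact set
which $\dev$ maps homeomorphically onto a ball of $S^n$. Each ball lies in the
interior of a slightly larger one. The intersection of two balls of $S^n$ is
connected, so two local inverses of $\dev$ which agree at one of its points agree
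on all of it. Consequently,
\begin{equation}\label{inj}
B\cap B'\neq\emptyset\ \Longrightarrow\
\dev\text{ is injective on }B\cup B'\text{ and }\dev(B\cup B')\neq S^n.
\end{equation}
The last assertion holds because otherwise $\til{M}$ would contain, hence be equal
to, a copy of $S^n$.

For a ball $B\subset\til{M}$, let $\mc{L}(B)$ be the set of pairs $(z,\Sigma)$,
where $z\in\mc{L}(\dev B)$ and $\Sigma\subset B$ is the lift of $\Sigma_z$. For
$U\subset\til{M}$ open, put $\mc{L}(U):=\bigcup_{B\subset U}\mc{L}(B)$. By
(\ref{inj}), $\mc{L}(\til{M})$ is a manifold with a local diffeomorphism to
$\mc{O}$, and we pull back $\mu$ to it. The group $G$ acts properly on
$\mc{L}(\til M)$ and preserves $\mu$. If $\gamma\neq1$ fixes $(z,\Sigma)$, its
holonomy fixes $z$, and this holonomy is not trivial since $\gamma$ has no fixed
point in $\Sigma$. So the action is free outside a closed null set, which we
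discard. For a $G$-invariant set $\mc{A}$, we write $\mu(G\backslash\mc{A})$ for
the measure of a fundamental domain.

\begin{lem}\label{remove}
If $U\subset\til{M}$ is open and $e\in U$, then
$\mu\big(\mc{L}(U)\setminus\mc{L}(U\setminus\{e\})\big)\geq1/n!$.
\end{lem}
\textsl{Proof}: let $\Omega$ be the union of the interiors of the balls of $U$
which have $e$ as an interior point. By (\ref{inj}), $\dev$ is injective on
$\Omega$. Normalize by $\dev(e)=\infty$, and let $F:=S^n\setminus\dev\Omega$.

The set $F$ has at least two points. Otherwise $\Omega$ is a copy of $S^n$ or
$\rr^n$, so $\Omega\neq\til{M}$. Let $B$ be a small ball around a point of
$\pl\Omega$. Since $\dev B\cap\dev\Omega$ is connected, $\dev$ is injective on
$\Omega\cup B$, which is then a copy of $S^n$. This is excluded.

By Lemma \ref{onepoint}, $\mc{L}(\Omega)\setminus\mc{L}(\Omega\setminus\{e\})$ has
measure $1/n!$. It remains to prove that
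\[\mc{L}(\Omega)\cap\mc{L}(U\setminus\{e\})\subset\mc{L}(\Omega\setminus\{e\}).\]
Let $\Sigma$ be interior to two balls $B_0\subset\Omega$ and
$B_1\subset U\setminus\{e\}$. If $e\notin B_0$ there is nothing to prove. If not,
we enlarge $B_0$ so that $e$ is interior to it. By (\ref{inj}) we may regard both
balls as subsets $\{h_0\geq0\}$ and $\{h_1\geq0\}$ of $S^n\subset\rr^{n+1}$, with
$h_0$ and $h_1$ affine. The balls $B_t=\{(1-t)h_0+th_1\geq0\}$ are contained in
$B_0\cup B_1$ and have $\Sigma$ in their interior. There is $t_0\in(0,1)$ such that
$e\in\pl B_{t_0}$ and $e\notin B_t$ for $t>t_0$. A slight enlargement of $B_{t_0}$
shows that $B_{t_0}\subset\Omega$. Hence $B_t\subset\Omega\setminus\{e\}$ for $t$
slightly larger than $t_0$.
\qed

For finite sets $E_0\subset E\subset M$, with preimages $\til{E}_0$ and $\til{E}$
in $\til{M}$, we put
\[\mc{A}(E_0,E):=\mc{L}(\til{M}\setminus\til{E}_0)\setminus
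\mc{L}(\til{M}\setminus\til{E}).\]
We wish to remove the points of $\til{E}\setminus\til{E}_0$ one at a time, in a
$G$-invariant manner. This can be done on average, by a mass transport argument
of the type used in \cite{BLPS}.

\begin{lem}\label{transport}
We have $\mu(G\backslash\mc{A}(E_0,E))\geq|E\setminus E_0|/n!$.
\end{lem}
\textsl{Proof}: attach to the points $e\in\til{E}\setminus\til{E}_0$ independent
random numbers $t_e$, uniformly distributed in $[0,1]$. Let $U_e$ be the
complement of $\til{E}_0\cup\{e';\ t_{e'}<t_e\}$. The sets
$\mc{L}(U_e)\setminus\mc{L}(U_e\setminus\{e\})$ lie in $\mc{A}(E_0,E)$, and almost
surely they are pairwise disjoint. Let $p_e$ be the expectation of the indicator
function of the set attached to $e$. (It is measurable, since countably many balls
suffice to define $\mc{L}$.) Then $\sum_ep_e\leq1$ and
$p_{\gamma e}\circ\gamma=p_e$, and Lemma \ref{remove} gives
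$\int p_e\,d\mu\geq1/n!$. If $\mc{F}$ is a fundamental domain of $\mc{A}(E_0,E)$,
we conclude that
\[\mu(\mc{F})\geq\sum_e\int_{\mc{F}}p_e\,d\mu
=\sum_{e\bmod G}\int p_e\,d\mu\geq\frac{|E\setminus E_0|}{n!}.\]
\qed

\subsection{Proofs of the theorems}
We shall use the following observation twice. Let $B\subset B^+$ be concentric
Euclidean balls whose radii differ by $3d$, and let $F$ be a set which meets every
Euclidean ball of radius $d$ contained in $B^+$. Then
\begin{equation}\label{small}
\text{every ball of $S^n$ which meets $B$ and misses $F$ is contained in $B^+$.}
\end{equation}
Indeed, let $p$ be a point of such a ball lying in $B$. The ball cannot contain a
Euclidean ball of radius $d$ containing $p$. So it is itself a Euclidean ball of
radius less than $d$.

\medskip
\textsl{Proof of Theorem \ref{main}}: suppose first that $G=\pi_1(M)$ is finite.
Then $M=G\backslash S^n$, with $G\subset O(n+1)$ after conjugation. On spherical
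harmonics of degree $l$, the eigenvalue of $P_k$ is (see \cite{Br})
\begin{equation}\label{sphere}
\prod_{j=1}^k\Big(l+\ndemi+j-1\Big)\Big(l+\ndemi-j\Big).
\end{equation}
By Weyl's law, the invariant harmonics of degree $l\leq k-\ndemi$ span a space of
dimension $(2+o(1))k^n/(|G|\,n!)$. If $n$ is even, this space is $\ker P_k$. If $n$
is odd, then $\ker P_k=0$, and for these degrees the eigenvalues of $P_k$ and
$P_{k+1}$ have opposite signs. In neither case is $i_k(M)=o(k^n)$.

If $\til{M}=\rr^n$, then $G$ consists of similarities acting freely, hence of
isometries. So $M$ is flat, $P_k=\Delta^k$ and $i_k(M)=1$. We may thus assume that
we are in the setting of the previous subsection. Fix $\eta>0$.

\medskip
\textsl{Choice of the balls.} Take finitely many pairs of balls
$B_i^-\subset\operatorname{int}B_i$ of $\til{M}$, concentric in some Euclidean
coordinate, such that the translates of the $B_i^-$ cover $\til{M}$. Let
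$E_0\subset M$ be a sufficiently dense finite set. By (\ref{inj}) and
(\ref{small}), each ball of $\til{M}\setminus\til{E}_0$ is contained in a translate
of some $B_i$. Hence
\[\mc{L}(\til{M}\setminus\til{E}_0)\subset\mc{U}:=
\bigcup_{i}\bigcup_{\gamma\in G}\gamma\mc{L}(B_i).\]
By Lemma \ref{transport}, we can add finitely many balls to the family $(B_i)$ so
that
\[\mu\big(G\backslash(\mc{U}\cap\mc{A}(\emptyset,E_0))\big)\geq|E_0|/n!-\eta .\]
For every finite $E\supset E_0$, the set $\mc{A}(\emptyset,E)$ is the disjoint
union of $\mc{A}(\emptyset,E_0)$ and of $\mc{A}(E_0,E)\subset\mc{U}$. The same
lemma gives
\begin{equation}\label{volume}
\mu\big(G\backslash(\mc{U}\cap\mc{A}(\emptyset,E))\big)\geq|E|/n!-\eta .
\end{equation}

\textsl{Choice of $E$.} We identify a neighbourhood $U_i$ of $B_i$ with an open
subset of $\rr^n$, by means of $\dev$ and a M\"obius transformation. This defines
a chart $\iota_i:U_i\to M$. Take a larger concentric ball $B_i^+\subset U_i$ and a
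function $\phi_i\in C_0^\infty(U_i)$ equal to $1$ near $B_i^+$. Fix $\tau$ so large
that, for every density $f$ on $M$, the function
$f_i:=\Theta_{\phi_i}\iota_i^*f\in C_0^\infty(\rr^n)$ equals $\iota_i^*f$ near
$B_i^+$. By (\ref{theta}) and Proposition \ref{high}, if $E\supset E_0$ is
sufficiently dense and $k$ is large, then $Q$ is positive definite on
$\mc{H}_k(E)$ and
\begin{equation}\label{control}
\sum_i\||D|^kf_i\|^2\leq CQ(f),\qquad f\in\mc{H}_k(E).
\end{equation}
We fix such a set $E$, dense enough for (\ref{small}) to apply to
$B_i\subset B_i^+$ and to the finite set
\[F_i:=(\til{E}\cap B_i^+)\cup\{\infty\},\]
which we can assume to have at least three points. If $z\in\mc{L}(B_i)$ is not in
$\mc{K}(F_i)$, then $\Sigma_z$ is interior to a ball missing $F_i$. By
(\ref{small}) this ball lies in $B_i^+$, so $z\in\mc{L}(\til{M}\setminus\til{E})$.
In other words,
\begin{equation}\label{inclusion}
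\mc{L}(B_i)\cap\mc{A}(\emptyset,E)\subset\mc{K}(F_i).
\end{equation}
By (\ref{volume}) and inner regularity, there are compact sets
$A_i\subset\mc{L}'(B_i)\cap\mc{A}(\emptyset,E)$ such that all the translates
$\gamma A_i$ are pairwise disjoint and
\[\sum_i\mu(A_i)\geq|E|/n!-2\eta .\]
All these choices are independent of $k$, and we now let $k\to\infty$.

\medskip
\textsl{The packets.} Let $\psi^i_{k,z}$ be the densities given by Lemma
\ref{packets} for $B_i$, extended by zero to $\til{M}$. For $c=(c_i)$ in
$\mc{G}:=\bigoplus_iL^2(A_i,k^n\mu)$, we define a density on $M$ by
\[\Psi c:=\sum_i\sum_{\gamma\in G}\gamma_*
\Big(k^n\int_{A_i}c_i(z)\psi^i_{k,z}\,d\mu(z)\Big).\]
As $P_k$ is local, $Q(\Psi c)$ is a finite sum of terms, indexed by the triples
$(i,j,\gamma)$ with $B_i\cap\gamma B_j\neq\emptyset$. We write
\[Q(\Psi c)=\cjg H_0c,c\cjd+\cjg H_1c,c\cjd,\]
where $H_0=\bigoplus_iV_{A_i}^*V_{A_i}$ collects the triples $(i,i,1)$. We have
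$0\leq H_0\leq1$. By Lemma \ref{toeplitz}(i), the number of eigenvalues of $H_0$
in $[\frac12,1]$ is at least
\begin{equation}\label{count}
\tra H_0-2\tra(H_0-H_0^2)\geq\big(|E|/n!-2\eta-o(1)\big)k^n.
\end{equation}

Consider any other triple. By (\ref{inj}), $B_i\cup\gamma B_j$ embeds in $\rr^n$
by a M\"obius map. Then $A_i$ and $\gamma A_j$ become disjoint compact subsets of
$\rr^{2n}$. The corresponding term of $H_1$ is $V^*V'$, where $V$ and $V'$ are the
contractions built in this coordinate from the packets $\psi^i_{k,z}$ and
$\gamma_*\psi^j_{k,z}$. Let $A$ be an open neighbourhood of $A_i$ whose closure
misses $\gamma A_j$. By (\ref{hs}) and Lemma \ref{toeplitz}(ii),
\[\|V^*V'\|_{\HS}\leq\|T_{A^c}V\|_{\HS}+\|T_AV'\|_{\HS}=o(k^{n/2}).\]
Thus $\|H_1\|_{\HS}^2=o(k^n)$.

Now let $f\in\mc{H}_k(E)$. Since $f_i=\iota_i^*f$ near $B_i^+$, we have
$\Pi_{k,F_i}|D|^kf_i=0$ by (\ref{orth}), and
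\[Q(\Psi c,f)=\sum_i\cjg V_{A_i}c_i,|D|^kf_i\cjd
=\sum_i\cjg(1-\Pi_{k,F_i})V_{A_i}c_i,|D|^kf_i\cjd .\]
With $Y:=\bigoplus_i(1-\Pi_{k,F_i})V_{A_i}$, the estimate (\ref{control}) gives
$|Q(\Psi c,f)|\leq C\|Yc\|\,Q(f)^{1/2}$. By (\ref{inclusion}), Proposition
\ref{finite}, Lemma \ref{toeplitz}(iii) and (\ref{hs}), we also have
$\|Y\|^2_{\HS}=o(k^n)$.

\medskip
\textsl{Conclusion.} For $c\in\mc{G}$ and $f\in\mc{H}_k(E)$, we have obtained
\[Q(\Psi c+f)\geq\cjg H_0c,c\cjd+\cjg H_1c,c\cjd-2C^2\|Yc\|^2+\tfrac12Q(f).\]
The operators $H_1$ and $2C^2Y^*Y$ have only $o(k^n)$ eigenvalues of modulus
greater than $\frac18$. In view of (\ref{count}), there is a subspace
$\mc{G}_0\subset\mc{G}$, of dimension at least $(|E|/n!-2\eta-o(1))k^n$, such that
\[Q(\Psi c+f)\geq\tfrac14\|c\|^2+\tfrac12Q(f),\qquad
c\in\mc{G}_0,\ f\in\mc{H}_k(E).\]
So $(c,f)\mapsto\Psi c+f$ is injective on $\mc{G}_0\oplus\mc{H}_k(E)$, and $Q$ is
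positive definite on its image. It follows that
\[i_k(M)\leq|E|\binom{k+n}{n}-\dim\mc{G}_0\leq(2\eta+o(1))k^n.\]
As $\eta$ is arbitrary, the theorem is proved.
\qed

\textsl{Proof of Theorem \ref{res}}: by the discussion of (\ref{sphere}), a
component $M$ of $M_0$ contributes $\chi(M)k^n/n!+o(k^n)$ to $d_k$. Indeed
$\chi(M)=2/|\pi_1(M)|$ if $n$ is even, and $\chi(M)=0$ if $n$ is odd. By Theorem
\ref{main}, the other components of $\pl\bar{X}$ contribute $o(k^n)$. Summing over
$k$ gives (i). Under the assumptions of (ii) we have $\chi(M_0)=0$, so
(\ref{sharp}) follows from (i), (\ref{upper}) and (\ref{lower}).

In (iii), the developing map of each boundary component omits the limit set of
$\Gamma$, which is not empty. Hence $M_0=\emptyset$. If $n$ is odd, Epstein's
formula in the appendix of \cite{PP} says that $0$-vol$(X,g)$ is a non-zero
multiple of $\chi(X)$. So (ii) applies whenever $\chi(X)\neq0$.

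Finally, we equate the two expressions of the wave trace in \cite[Th.~1.1]{GN},
using Epstein's formula again. If $l_0$ is the length of the shortest closed
geodesic, this gives
\begin{equation}\label{trace}
\sum_\la m(\la)e^{(\la-\ndemi)t}+\sum_{k\geq1}d_ke^{-kt}
=\chi(X)\frac{2\cosh\frac t2}{(2\sinh\frac t2)^{n+1}}
\end{equation}
as distributions on $(0,l_0)$. We test (\ref{trace}) on $Rh(Rt)$ with $R$ large.
Since $d_k=o(k^n)$, the second sum contributes $o(R^{n+1})$. The right-hand side
contributes $2\chi(X)R^{n+1}\int h(t)t^{-n-1}dt+O(R^{n-1})$, and (\ref{weyl})
follows.
\qed

\end{document}
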